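\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\Gamma}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}

\begin{document}

\title[$\ell_p$-cohomology at the critical exponent]{The $\ell_p$-Cohomology of a Hyperbolic Group Vanishes at Its Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that nonvanishing of the first $\ell_p$-cohomology of a hyperbolic group is an open condition on $p\in(1,\infty)$, with no hypothesis on the boundary. This comes from a self-improvement theorem: classes whose energy decays exponentially are dense.
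\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Outline of Results}

In this paper we determine what happens to the first $\ell_p$-cohomology of a hyperbolic group at the exponent where it begins to be nonzero. Let $\G$ be a non-elementary hyperbolic group with a fixed finite symmetric generating set, and let $1<p<\infty$. For $u\colon\G\to\R$, write $|\nabla u|(x)$ for the maximum of $|u(y)-u(x)|$ over the neighbors $y$ of $x$ in the Cayley graph. Set
$$
D_p:=\{u : |\nabla u|\in\ell^p(\G)\},\qquad \ell_pH^1(\G):=D_p/(\ell^p(\G)+\R).
$$
The \emph{tail energy} of $u$ is $T_n(u):=\sum_{|x|\ge n}|\nabla u|(x)^p$. Membership in $D_p$ says only that this tends to zero. Our first result supplies a rate.

\begin{thm}\label{thm1}
There is $\alpha>0$, depending on $\G$, its generating set and $p$, with the following property. For every $u\in D_p$ and $\eta>0$ there is $v\in D_p$ with
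$$
\|\nabla(u-v)\|_p<\eta,\qquad T_n(v)=O(e^{-\alpha n}).
$$
The function $v$ has a H\"older continuous extension to $\bG:=\G\cup\partial\G$. If $u$ extends continuously to $\bG$, we may also require $\sup|u-v|<\eta$.
\end{thm}

Exponential decay leaves room to lower the exponent. Let $\A_p$ be the algebra of functions in $D_p$ that extend continuously to $\bG$. The \emph{$\ell_p$-equivalence relation} $\sim_p$ identifies two points of $\partial\G$ when no element of $\A_p$ distinguishes them \cite{Gromov,BK2}.

\begin{thm}\label{thm2}
For every $p\in(1,\infty)$ there is $p_0\in[1,p)$ such that for all $q\in(p_0,p)$ the natural map $\ell_qH^1(\G)\to\ell_pH^1(\G)$ has dense image, and the relations $\sim_q$ and $\sim_p$ coincide.
\end{thm}

Following Pansu and Gromov \cite{Pansu,Gromov}, define the \emph{critical exponent}
$$
p(\G):=\inf\{p>1:\ell_pH^1(\G)\ne0\}\in[1,\infty).
$$
It is a quasi-isometry invariant. The cohomology is zero below $p(\G)$ and nonzero above it, and Theorem \ref{thm2} decides the remaining case.

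\begin{cor}\label{cor1}
For $1<p<\infty$ we have $\ell_pH^1(\G)\ne0$ if and only if $p>p(\G)$. In particular, if $p(\G)>1$ then $\ell_{p(\G)}H^1(\G)=0$.
\end{cor}

The case $p=2$ shows that the critical exponent alone detects the positivity of the first $\ell^2$-Betti number.

\begin{cor}\label{cor2}
A non-elementary hyperbolic group has $b_1^{(2)}(\G)>0$ if and only if $p(\G)<2$.
\end{cor}

\begin{rmk}
Hyperbolicity without a group action is not enough. Give $[1,\infty)\times(\R/2\pi\Z)^2$ the metric $dt^2+e^{2t}(t^4dx^2+dy^2)$. The function $\sin x$ has finite $2$-energy. On the other hand, if $u$ has finite $p$-energy with $1<p<2$, then $u(t,\cdot)$ converges in $L^p$ of the torus while its gradient on the torus tends to zero in $L^p$ along a sequence. So its boundary value is constant.
\end{rmk}

\subsection{The critical exponent and conformal dimension}

Earlier work locates $p(\G)$ by comparing it with the Ahlfors regular conformal dimension $Q$ of $\partial\G$. The number $Q$ is the infimum of the $p$ for which $\A_p$ separates the points of $\partial\G$ \cite{BK2}, so $p(\G)\le\max\{1,Q\}$.

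\begin{ex}
For cocompact lattices in rank one Lie groups, Pansu showed that $\ell_pH^1(\G)\neq0$ exactly when $p>Q$ \cite{Pansu}. Bourdon and Pajot extended this to boundaries with the Loewner property \cite{BP}. For continuous cohomology, Bourdon and Kleiner identified the critical exponent with $Q$ under the Combinatorial Loewner Property \cite{BK1,BK2}.
\end{ex}

At the exponent $Q$ a self-improvement mechanism is available. The combinatorial modulus of the family of all large curves is submultiplicative, so it decays exponentially as soon as it tends to zero \cite{BK1}; compare Keith and Laakso \cite{KL}. This is the closest precedent for Theorem \ref{thm1}. It concerns all large curves at once, and so does not apply when $\sim_p$ has a class that is neither a point nor the whole boundary.

\begin{ex}
Such classes do occur, and $p(\G)$ can be strictly smaller than $Q$. Examples come from amalgamated products \cite{B,BK2}. For hyperbolic Coxeter groups, Bourdon and Kleiner proved that every class of $\sim_p$ is a point or the limit set of a parabolic subgroup \cite{BK1}.
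\end{ex}

We know of no earlier result that decides the endpoint for a general hyperbolic group. To do so we need enough control of the classes of $\sim_p$ to run an iteration around them.

\subsection{Self-improvement as iteration}\label{sec:outline}

The proof of Theorem \ref{thm1} has three ingredients. The first two are preparatory, and we give their proofs in full. To begin with, we can restrict attention to continuous functions.

\begin{prop}\label{prop:cont}
For every $u\in D_p$ and $n\geq 0$ there is $u'\in\A_p$ with $u'=u$ on $\{|x|\le n\}$ and $|\nabla u'|\le|\nabla u|$.
\end{prop}

Next we need a substitute for the description of classes in the Coxeter case.

\begin{defn}
For a closed set $F\subset\partial\G$ and an integer $r\ge0$, the \emph{hull} $H_r(F)$ is the set of $x\in\G$ within distance $r$ of a bi-infinite geodesic with both endpoints in $F$.
\end{defn}

\begin{prop}\label{prop:finite}
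Let $\sim$ be a closed $\G$-invariant equivalence relation on $\partial\G$ with connected classes. For every $r$, only finitely many classes $F$ satisfy $e\in H_r(F)$.
\end{prop}

The third ingredient is the step that we iterate. It discards a function outside a ball and rebuilds it from translates of finitely many fixed functions. The new tail then decays at a rate independent of the original function.

\begin{prop}\label{prop:replace}
There are positive integers $c\le n_0$, a constant $C$, and numbers $\epsilon_N\to0$ with the following property. For every $u\in\A_p$ and $n\ge n_0$ there is $\tilde u\in\A_p$ with $\tilde u=u$ on $\{|x|\le n\}$ and
$$
T_n(\tilde u)\le C\,T_{n-c}(u),\qquad T_{n+N}(\tilde u)\le\epsilon_N\,T_{n-c}(u)\quad(N\ge1).
$$
\end{prop}

Choosing $N$ with $\epsilon_N\le1/2$ and applying the proposition every $N+c$ levels halves the tail energy each time.

\subsection{Notation and conventions}

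We write $d$ for the word metric, $e$ for the identity, and $|x|=d(e,x)$, with $|\xi|=\infty$ for $\xi\in\partial\G$. The Gromov product is $(x|y)_z$, and we omit $z$ when $z=e$. We fix $\varepsilon>0$ and a metric $\rho$ inducing the topology of $\bG$ such that
$$
\rho(x,y)\asymp e^{-\varepsilon(x|y)}\qquad(x\ne y);
$$
see \cite{GH,BK2}. The letter $C$ and the symbol $O(1)$ denote constants depending only on $\G$, its generating set and $p$. Logarithms are to base~$2$. Shannon entropy and mutual information are denoted by $\Ent$ and $\Inf$. The standard facts (H1)--(H4) and (E1)--(E3) are stated in Appendix \ref{app}.

\subsection{Outline of the paper}

Section \ref{sec:decomp} proves Proposition \ref{prop:finite} by an entropy argument, and involves no $\ell_p$-cohomology. Section \ref{sec:functions} proves Propositions \ref{prop:cont} and \ref{prop:replace}. In Section \ref{sec:critical} we carry out the iteration and deduce the theorems and corollaries above.

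\section{Invariant Decompositions of the Boundary}\label{sec:decomp}

Throughout this section $\sim$ is as in Proposition \ref{prop:finite}. The quotient $\partial\G/\!\sim$ is compact and metrizable. Let $Y_r$ be the set of classes $F$ with $e\in H_r(F)$. It is closed in the quotient, since a sequence of geodesics meeting a fixed ball has a convergent subsequence. As $Y_r\subset\bigcup_{|g|\le r}gY_0$, it suffices to prove that $Y_0$ is finite.

We will show that an exponentially large family of paths in a hull must spend a definite part of its time near classes with infinite stabilizer. If $Y_0$ were infinite, we could build a large family that avoids these classes.

\subsection{Hulls, chains and trees}

\begin{lem}\label{lem:overlap}
Let $F_j$ and $G$ be classes. If $H_r(F_j)\cap H_r(G)$ contains a point $y_j$ with $|y_j|\to\infty$, then $F_j\to G$ in $\partial\G/\!\sim$. In particular, $H_r(F)\cap H_r(G)$ is finite when $F\ne G$.
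\end{lem}

\begin{proof}
By thinness of triangles, a point $y\in H_r(F)$ is within $r+O(1)$ of a ray from $e$ to a point of $F$. Hence $\rho(y_j,F_j)\to0$ and $\rho(y_j,G)\to0$, and the quotient map is uniformly continuous.
\end{proof}

We give the set of finite binary words the metric of the rooted binary tree, also denoted $d$. The next lemma is the only place in this section where connectedness is used.

\begin{lem}\label{lem:tree}
There are positive integers $R>\kappa$ and $r$ such that every $F\in Y_0$ admits a map $w\mapsto x_w$ from finite binary words to $H_r(F)$, with $x_\emptyset=e$ and
\begin{equation}\label{eq:tree}
|d(x_w,x_{w'})-R\,d(w,w')|\le\kappa.
\end{equation}
\end{lem}

\begin{proof}
There is $d_0>0$ such that every $F\in Y_0$ has $\rho$-diameter at least $2d_0$. Since $F$ is connected, for $\xi\in F$ and $0<t\le d_0$ some point of $F$ is at distance exactly $t$ from $\xi$. Take $R$ with $e^{-\varepsilon R}\le1/5$. Starting from any $\xi_\emptyset\in F$, choose points of $F$ with
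$$
\xi_{w0}=\xi_w,\qquad\rho(\xi_{w1},\xi_w)=d_0e^{-\varepsilon R|w|}.
$$
Let $x_w$ be the point at distance $R|w|$ from $e$ on a ray to $\xi_w$.

Suppose the longest common prefix of $w$ and $w'$ has length $l$. Summing geometric series gives $\rho(\xi_w,\xi_{w'})\le\frac32d_0e^{-\varepsilon Rl}$. It also gives $\rho(\xi_w,\xi_{w'})\ge\frac12d_0e^{-\varepsilon Rl}$ if neither word is a prefix of the other. In all cases
$$
\min\{R|w|,R|w'|,(\xi_w|\xi_{w'})\}=Rl+O(1).
$$
Now (H1) gives \eqref{eq:tree} with $\kappa$ independent of $R$, so we may take $R>\kappa$. Finally, since $e\in H_0(F)$, every ray from $e$ to $F$ lies in $H_r(F)$ for a uniform $r$.
\end{proof}

Fix these constants, and abbreviate $H(F)=H_r(F)$ and $Y=Y_r$.

\begin{defn}
A \emph{tree in $F$} is any map $w\mapsto x_w\in H(F)$ satisfying \eqref{eq:tree}, with arbitrary root. A \emph{chain} is a sequence $(x_i)$ in $\G$, indexed by an interval of $\Z$, with $|d(x_i,x_j)-R|i-j||\le\kappa$. Its \emph{increments} are the elements $x_{i-1}^{-1}x_i$.
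\end{defn}

A tree is injective because $R>\kappa$. Given a tree, a word $w$ of length $n$ determines a chain $x_0,\dots,x_n$, where $x_i$ is the image of the prefix of length $i$. All increments lie in the ball of radius $R+\kappa$ about $e$, whose cardinality we write as $2^\Lambda$.

For distinct classes $F,G$ with intersecting hulls, let $Z(F,G)$ be the center of the finite set $H(F)\cap H(G)$, as in (H3). A chain first moves toward this center and then away from it. The next lemma records the consequence that we need.

\begin{lem}\label{lem:turn}
There is a constant $K$ and, for such pairs $F,G$, a family of sets $P(F,G,x,t)\subset\G$, where $x\in\G$ and $t\geq0$, with these properties:
\begin{enumerate}
\item $|P(F,G,x,t)|\le K$, and $P(gF,gG,gx,t)=gP(F,G,x,t)$;
\item every chain $x_0,\dots,x_n$ has a \emph{turning time} $\tau\in\{0,\dots,n\}$ with
$$
x_\tau\in P(F,G,x_0,\tau)\cap P(F,G,x_n,n-\tau).
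$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $z\in Z(F,G)$. Some point of $[x_0,x_n]$ is uniformly close to both $[x_0,z]$ and $[x_n,z]$. By (H2), some $x_\tau$ is within a uniform distance $C_1$ of both. Define $P(F,G,x,t)$ to be the set of $y$ with $|d(x,y)-Rt|\le\kappa$ that lie within $C_1$ of a geodesic from $x$ to a point of $Z(F,G)$. Since $Z(F,G)$ has uniformly bounded diameter, so does this set.
\end{proof}

We always use the smallest turning time.

\subsection{Entropy of invariant measures}

Let $\Omega$ be the set of bi-infinite chains $\omega=(x_i)$ with $x_0=e$ that are contained in $H(F)$ for some class $F$. By Lemma \ref{lem:overlap} this class is unique; we denote it by $\pi(\omega)\in Y$. Since $\{F:x\in H(F)\}=xY$ is closed for every $x$, the space $\Omega$ is compact and $\pi$ is continuous. Recording increments makes $\Omega$ a subshift over a finite alphabet, and the shift $\sigma$ satisfies $\pi(\sigma^k\omega)=x_k^{-1}\pi(\omega)$.

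Lemma \ref{lem:overlap} also shows that $\pi(\omega)$ is determined by the past $(x_i)_{i\le0}$ alone, and by the future $(x_i)_{i\ge0}$ alone. By compactness it is a continuous function of either.

Let $\Sigma\subset Y$ be the set of classes with infinite stabilizer. By (H4), each of them contains a fixed point of an element of infinite order. So $\Sigma$ is countable. The event $\{\pi\in\Sigma\}$ is shift-invariant.

\begin{lem}\label{lem:entropy}
If $m$ is a shift-invariant probability measure on $\Omega$ with $m(\pi\in\Sigma)=0$, then the random element $x_n\in\G$ satisfies $\Ent(x_n)=o(n)$.
\end{lem}

\begin{proof}
The law of $\pi$ has no atoms. Indeed, if $m(\pi=F)>0$, Poincar\'e recurrence gives a chain with $x_k^{-1}F=F$ for infinitely many $k$, so $F\in\Sigma$.

Let $W=(x_1,\dots,x_n)$. Take two chains with law $m$ that share the value of $W$ and are conditionally independent given $W$. Let $F,G$ be their classes. Since $W$ takes finitely many values, $F\ne G$ almost surely. Both hulls contain $e$, so $x_0,\dots,x_n$ has a turning time $\tau$ for the pair $F,G$.

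The element $x_\tau$ is a function of $(W,\tau)$, and has at most $K$ possible values given $(F,G,\tau)$. Therefore
\begin{align*}
\Ent(x_\tau)&=\Inf(x_\tau;F,G)+\Ent(x_\tau\mid F,G)\\
&\le\Inf(W;F,G)+2\log(n+1)+\log K.
\end{align*}
By (E1), $\Inf(W;F,G)\le2\,\Inf(W;F)$. This is $o(n)$ by (E2), as $F$ is a function of the past.

The same argument applies to $x_n^{-1}x_\tau\in P(x_n^{-1}F,x_n^{-1}G,e,n-\tau)$, because $x_n^{-1}F$ is a function of the increments after time $n$. So $\Ent(x_n^{-1}x_\tau)=o(n)$. These two elements together determine $x_n$.
\end{proof}

We produce invariant measures by averaging, as in the usual proof of the variational principle \cite{Walters}. Suppose we are given trees in classes $F_j$, integers $n_j\to\infty$, and nonempty sets $\W_j\subset\{0,1\}^{n_j}$. Choose $w\in\W_j$ and $s\in\{0,\dots,n_j-1\}$ uniformly and independently, and consider the pair
$$
\big((x_s^{-1}x_{s+i})_i,\ x_s^{-1}F_j\big).
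$$
Along a subsequence, these pairs converge in law to $(\omega,\pi(\omega))$, where $\omega$ has a shift-invariant law $m$ on $\Omega$. We call $m$ a \emph{limit measure} of $(\W_j)$, and always pass to the subsequence.

\begin{lem}\label{lem:large}
If $|\W_j|\ge2^{\theta n_j}$ for all $j$, then every limit measure has $m(\pi\in\Sigma)\ge\theta$.
\end{lem}

\begin{proof}
Let $\beta=m(\pi\in\Sigma)$; we may assume $\beta<1$. Fix $\eta>0$. Apply Lemma \ref{lem:entropy} and (E3) to $m$ conditioned on $\pi\notin\Sigma$. For all large $k$ we get $A\subset\G$ with $|A|\le2^{\eta k}$ and $m(x_k\notin A)\le\beta+\eta$.

Call a block $[s,s+k]\subset[0,n_j]$ exceptional if $x_s^{-1}x_{s+k}\notin A$. For large $j$, the expected number of exceptional blocks is at most $(\beta+2\eta)n_j$. Restricting $s$ to a suitable residue class modulo $k$ reduces this to $(\beta+2\eta)n_j/k$. These blocks cover all but $2k$ letters of $w$.

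Given the first $s$ letters, the next $k$ are determined by $x_s^{-1}x_{s+k}$. Their conditional entropy is thus at most $1+\eta k+k\,\mathbb P(\text{the block is exceptional})$. Summing,
$$
\theta n_j\le\Ent(w)\le2k+\frac{n_j}k(1+\eta k)+(\beta+2\eta)n_j.
$$
Let $j\to\infty$, then $k\to\infty$, then $\eta\to0$.
\end{proof}

\subsection{First entrances}

From now on set $\gamma=1/(4\Lambda+2)$ and $\theta=1-\gamma$. Let a tree, a class $G$ and a finite set $B\subset\Sigma$ be given. A word of length $n$ is a \emph{first entrance for $(G,B)$} if its chain lies in $H(G)$ and
$$
x_n^{-1}G\in B,\qquad x_s^{-1}G\notin B\quad(0\le s<n).
$$

\begin{lem}\label{lem:entrance}
There is a finite set $B_0\subset\Sigma$ with the following property. If $B_0\subset B\subset\Sigma$ and $B$ is finite, then for all sufficiently large $n$, every tree and every class $G$ have at most $2^{\theta n}$ first entrances for $(G,B)$ of length $n$.
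\end{lem}

\begin{proof}
Suppose not. Then there are finite sets $B_j$ increasing to $\Sigma$, integers $n_j\ge j(1+\log|B_j|)$, trees, and classes $G_j$ such that the set $\W_j$ of first entrances for $(G_j,B_j)$ of length $n_j$ has more than $2^{\theta n_j}$ elements. Let $m$ be a limit measure. By Lemma \ref{lem:large}, $m(\pi\in\Sigma)\ge1-\gamma$. Choose a finite $B\subset\Sigma$ with $m(\pi\in\Sigma\setminus B)\le\gamma/2$.

Fix $k$. Call a string of $k$ increments \emph{recognizable} if it is the initial string of some $\omega\in\Omega$ with $\pi(\omega)\in B$ and $\pi(\sigma^k\omega)\in B$, and fix one such $\omega$ for each of these strings. Their total $m$-measure is at least $1-2\gamma$.

Take $j$ large enough that $B\subset B_j$, write $n=n_j$ and $G=G_j$, and let $w$ be uniform in $\W_j$. As in the previous proof, for large $j$ we can cover all but $2k$ letters by consecutive blocks $[s,s+k]$ so that the expected number of unrecognizable blocks is at most $3\gamma n/k$.

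A recognizable block comes with a class $F=x_s\pi(\omega)$ such that $x_s^{-1}F$ and $x_{s+k}^{-1}F$ lie in $B$. We have $F\ne G$ because $x_s^{-1}G\notin B_j$, and $x_s\in H(F)\cap H(G)$. So the block has a turning time $\tau\in\{0,\dots,k\}$ for $F,G$. Define the \emph{type} of the block to be $(\tau,x_s^{-1}F,x_{s+k}^{-1}F)$. Unrecognizable blocks get one further type, and $\tau=0$. There are at most $D=1+(k+1)|B|^2$ types. Let $S$ be the expected sum of $\tau$ over all blocks. We estimate $\Ent(w)$ in two ways.

First read the word forward. Given the first $s$ letters and the type of a recognizable block, we know $x_s$ and $F$. Hence $x_{s+\tau}$ has at most $K$ possible values, and it determines the next $\tau$ letters. This gives
\begin{equation}\label{eq:forward}
\theta n\le\Ent(w)\le n-S+\frac nk\log(KD).
\end{equation}

Now read backward. Reveal $x_n^{-1}G\in B_j$, and then the elements $x_s^{-1}x_n$ at the ends of the blocks, in decreasing order of $s$. On reaching the block $[s,s+k]$ we know $x_{s+k}^{-1}G$. If the block is recognizable, its type gives $x_{s+k}^{-1}F$ and $\tau$. Then $x_{s+k}^{-1}x_{s+\tau}$ has at most $K$ possible values, and $x_s^{-1}x_{s+\tau}$ has at most $2^{\Lambda\tau}$. For an unrecognizable block, $x_s^{-1}x_{s+k}$ has at most $2^{\Lambda k}$ values. Since $x_0^{-1}x_n$ determines $w$,
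\begin{equation}\label{eq:backward}
\theta n\le\log|B_j|+2k\Lambda+\Lambda(S+3\gamma n)+\frac nk\log(KD).
\end{equation}

Use \eqref{eq:forward} to bound $S$ in \eqref{eq:backward}, divide by $n$, and let $j\to\infty$. We obtain
$$
1-\gamma\le4\Lambda\gamma+(\Lambda+1)\frac{\log(KD)}k.
$$
The last term tends to zero as $k\to\infty$, contradicting the choice of $\gamma$.
\end{proof}

\subsection{Avoiding classes with infinite stabilizer}

Let $B\subset Y$ be finite and let $M\geq1$. A \emph{$(B,M)$-visit} of a class $F$ at a point $x\in H(F)$ is a class $G$ with
$$
x^{-1}G\in B,\qquad|H(F)\cap H(G)|\ge M.
$$
We allow $G=F$. Note that the second condition does not involve $x$.

\begin{lem}\label{lem:visit}
Given $B$ and $L$, the following hold for all sufficiently large $M$.
\begin{enumerate}
\item If $G$ is a visit of $F$ at $x$, then every point of $H(F)$ within $L$ of $x$ lies in $H(G)$.
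\item If $G,G'$ are visits of $F$ at $x,x'$ and $d(x,x')\le L$, then $G=G'$.
\item The classes having a visit at $e$ form a neighborhood of $B$ in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), translate $x$ to $e$, so that $G$ and $G'$ range over a finite set. By Lemma \ref{lem:overlap}, taking $M$ large forces $F$ into any prescribed neighborhood of $G$, and likewise of $G'$. This gives (2). It also gives (1), since $\{F:y\notin H(F)\}$ is open for each $y$.

For (3), suppose $F_j\in Y$ converge to $G\in B$. Geodesics with endpoints in $F_j$ that pass within $r$ of $e$ subconverge to a geodesic with endpoints in $G$. Hence $|H(F_j)\cap H(G)|\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Suppose $Y_0$ is infinite. Choose finite sets $B_1\subset B_2\subset\cdots$ that contain $B_0$ and have union $\Sigma$. Fix $\lambda$ with $2^\theta<\lambda<2$. Choose integers $t_i\ge1$ so large that Lemma \ref{lem:entrance} applies to $B_i$ with $n=t_i$, and
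\begin{equation}\label{eq:sum}
\sum_i2^{\theta t_i}\lambda^{1-t_i}\le2-\lambda.
\end{equation}
Put $L_i=Rt_i+\kappa$, and take $M_i$ from Lemma \ref{lem:visit} for $B_i$ and $2L_i$. We call a $(B_i,M_i)$-visit an \emph{$i$-visit}. Let $U_i\subset Y$ be an open neighborhood of $B_i$ whose elements have an $i$-visit at $e$.

Fix $j$. Let $E_j$ be the finite set of classes $gb$ with $b\in B_i$ and $|g|\le L_i$ for some $i\le j$. Choose $F\in Y_0\setminus E_j$, and a tree in $F$ rooted at $e$. A word of length $n\ge t_i$ is \emph{$i$-forbidden} if $F$ has an $i$-visit $G$ at $x_n$ such that $x_s^{-1}G\notin B_i$ for $n-t_i\le s<n$. A word is \emph{good} if none of its prefixes, itself included, is $i$-forbidden for any $i\le j$.

We count good words by a standard argument for forbidden patterns; compare \cite{Miller}. Consider the $i$-forbidden words obtained by adding $t_i$ letters to a fixed word $w_0$. By Lemma \ref{lem:visit}(2) they all have the same $G$. By Lemma \ref{lem:visit}(1), the added letters form a first entrance for $(G,B_i)$ in the subtree rooted at $x_{w_0}$. So there are at most $2^{\theta t_i}$ of them. If $a_n$ is the number of good words of length $n$, with $a_n=0$ for $n<0$, then
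$$
a_{n+1}\ge2a_n-\sum_{i\le j}2^{\theta t_i}a_{n+1-t_i}.
$$
Induction and \eqref{eq:sum} give $a_{n+1}\ge\lambda a_n$. Thus $a_n\ge\lambda^n\ge2^{\theta n}$.

Next, suppose $G$ is an $i$-visit at the point $x_n$ of a good word, with $i\le j$. If $n\ge t_i$, then $G$ is also an $i$-visit at an earlier point, since that prefix is not forbidden. Repeating this, $G$ is an $i$-visit at some $x_s$ with $s<t_i$. Hence $G\in E_j$, and in particular $G\ne F$. So $x_n$ lies in the finite set $\bigcup_{G\in E_j}H(F)\cap H(G)$. There is therefore $s_j\geq1$ such that no good word has an $i$-visit with $i\le j$ after time $s_j$.

Finally let $\W_j$ be the set of good words of length $n_j=js_j$, and let $m$ be a limit measure. Since $U_i$ is open, the last paragraph gives $m(\pi\in U_i)=0$ for every $i$. Hence $m(\pi\in\Sigma)=0$, which contradicts Lemma \ref{lem:large}.
\end{proof}

\begin{cor}\label{cor:bounded}
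For every $t$ there is $M(t)$ such that $|H_t(F)\cap H_t(G)|\le M(t)$ for all distinct classes $F,G$.
\end{cor}

\begin{proof}
Translate a point of the intersection to $e$. There are then finitely many possible pairs, and Lemma \ref{lem:overlap} applies to each.
\end{proof}

\section{Modifying Functions of Finite Energy}\label{sec:functions}

In this section we first make a function continuous, and then replace its tail.

\subsection{Continuous functions}

The following is a discrete form of Lebesgue's straightening by truncation. Choose for each $x\ne e$ a neighbor closer to $e$, called its parent. For $|x|\ge k$, let $a_k(x)$ be the ancestor of $x$ with $|a_k(x)|=k$.

\begin{lem}\label{lem:straighten}
Let $u\in D_p$ and $\eta>0$. For all sufficiently large $k$ there is $u'$ with $|\nabla u'|\le|\nabla u|$, with $u'=u$ on $\{|x|\le k\}$, and with $|u'(x)-u'(a_k(x))|\le3\eta$ for $|x|\ge k$.
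\end{lem}

\begin{proof}
Let $b_i=b\,e^{-\varepsilon i/(2p)}$, with $b$ chosen so that $\sum_{i\ge1}b_i=1$. Call $y$ \emph{steep} if $|y|=k+i$ with $i\ge1$, and the values of $u$ at $y$ and its parent differ by more than $\eta b_i$. There are at most $(b\eta)^{-p}e^{\varepsilon i/2}T_k(u)$ steep vertices at level $k+i$. Call a vertex \emph{bad} if it is steep or descends from a steep vertex. If $|x|\ge k$ and $x$ is not bad, then $|u(x)-u(a_k(x))|\le\eta$.

The set consisting of $y$, its descendants and their neighbors has $\rho$-diameter at most $Ce^{-\varepsilon|y|}$. The sum of these diameters over all steep $y$ is at most $C\eta^{-p}T_k(u)e^{-\varepsilon k}$. This is less than $e^{-\varepsilon k}$ for large $k$.

Let $V$ be a connected component of the set of bad vertices in the Cayley graph, and let $V^+$ be $V$ together with its neighbors. Any two points of $V^+$ are linked by a finite sequence of distinct sets of the above kind, with consecutive sets intersecting. So $V^+$ has $\rho$-diameter at most $e^{-\varepsilon k}$. By (H1), the points $a_k(x)$ for $x\in V^+$ are at uniformly bounded distance from each other. Since $|\nabla u|\to0$ at infinity, for large $k$ the values $u(a_k(x))$ are all within $\eta$ of a constant $c_V$.

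On each $V$, let $u'$ be the truncation of $u$ to $[c_V-2\eta,c_V+2\eta]$. Elsewhere let $u'=u$. The values of $u$ on $V^+\setminus V$ already lie in this interval, so no increment along an edge increases. The other assertions are immediate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
Apply Lemma \ref{lem:straighten} repeatedly, with $\eta_j=2^{-j}$ and levels $n\le k_1<k_2<\cdots$. The resulting functions stabilize on every ball. Their limit $u'$ satisfies $|\nabla u'|\le|\nabla u|$, and
$$
|u'(x)-u'(a_{k_j}(x))|\le3\cdot2^{-j}\qquad(k_j\le|x|\le k_{j+1}).
$$
By telescoping, the left side is at most $6\cdot2^{-j}$ for all $|x|\ge k_j$. If $(x|x')\ge k_j$, then $a_{k_j}(x)$ and $a_{k_j}(x')$ are at bounded distance. As $|\nabla u'|\to0$, the function $u'$ is uniformly continuous for $\rho$, and so extends to $\bG$.
\end{proof}

\subsection{Cutoff functions}

From now on, ``class'' refers to $\sim_p$. This relation is closed and $\G$-invariant, and its classes are connected \cite[Proposition 10.1]{BK1}. So Section \ref{sec:decomp} applies. For $u\in\A_p$ we write $u(F)$ for the value of $u$ on a class $F$.

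Functions in $\A_p$ cannot cut across a class. The next lemma says that this is the only obstruction to finding cutoff functions.

\begin{lem}\label{lem:cutoff}
For every $L$ there are $f_1,\dots,f_l\in\A_p$ and an integer $N_0>L$ such that the function
$$
\psi(\xi,\zeta):=\min\Big\{1,\Big(\sum_{i=1}^l|f_i(\xi)-f_i(\zeta)|-1\Big)_+\Big\}
$$
on $\bG\times\bG$ has the following properties.
\begin{enumerate}
\item If $\psi(\xi,\zeta)>0$, then $(\xi|\zeta)\le N_0$.
\item Suppose a geodesic from $\xi$ to $\zeta$ passes through $e$, that $|\xi|,|\zeta|\ge N_0$, and that $\psi(\xi,\zeta)<1$. Then its vertices within distance $L$ of $e$ lie in $H_0(F)$ for a single class $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $C(\partial\G)$ is separable, there is a sequence $g_1,g_2,\dots$ in $\A_p$ separating the classes. Suppose that for every $l$, statement (2) fails with $f_i=l\,g_i$ and $N_0=l$. The offending geodesics subconverge to a bi-infinite geodesic, at whose endpoints every $g_i$ takes equal values. These endpoints lie in one class. Along the subsequence the geodesics eventually agree with the limit within distance $L$ of $e$, a contradiction.

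So (2) holds for some $l$. After enlarging $N_0$, (1) follows from the uniform continuity of the $f_i$.
\end{proof}

Where the cutoffs do not reach, we will use the value of the function on the nearby class. The cost is controlled by a Hardy-type inequality.

\begin{lem}\label{lem:hardy}
There is $C$ such that for all $u\in\A_p$, all classes $F$ and all $x\in H_0(F)$,
$$
|u(x)-u(F)|^p\le C\sum_{y\,:\,(e|y)_x\le C}|\nabla u|(y)^p.
$$
\end{lem}

\begin{proof}
Translating Lemma \ref{lem:tree}, we get a tree in $F$ rooted at $x$. Its infinite branches converge to points of $F$. By \eqref{eq:tree}, $(x_{0w}|x_{1w'})_x=O(1)$ for all $w,w'$. By hyperbolicity there is therefore a letter $a\in\{0,1\}$ with $(e|x_{aw})_x=O(1)$ for all $w$.

Let $g(y)$ be the sum of $|\nabla u|$ over the ball of radius $R+\kappa$ about $y$. It bounds the change in $u$ along a step of the tree that ends at $y$. Averaging over the infinite branches that begin with $a$,
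$$
|u(x)-u(F)|\le\sum_w2^{-|w|}g(x_{aw}).
$$
With $p'=p/(p-1)>1$, the series $\sum_w2^{-p'|w|}$ converges. The points $x_{aw}$ are distinct, so H\"older's inequality finishes the proof.
\end{proof}

\subsection{Replacing the tail}

\begin{proof}[Proof of Proposition \ref{prop:replace}]
By (H1) there is an integer $C_0$ such that geodesics from $e$ to $y$ and $y'$ are $C_0$-close at every time $t\le(y|y')$. Fix an integer $L>M(C_0)$, with $M$ as in Corollary \ref{cor:bounded}. Take $f_i$, $\psi$ and $N_0$ from Lemma \ref{lem:cutoff}. None of these depends on $u$ or $n$. We assume $n\geq n_0\ge N_0$.

\emph{Construction.} For each $y\in\bG$ with $|y|\ge n$, choose a geodesic from $e$ to $y$, and let $a(y)$ be its vertex at level $n$. For $|x|=n$ put
$$
\psi_x(y):=\psi(x^{-1},x^{-1}y),\qquad\Psi:=\sum_{|x|=n}\psi_x.
$$
These functions are continuous on $\bG$. If $\psi_x(y)>0$, then $(e|y)_x\le N_0$, and so
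\begin{equation}\label{eq:support}
d(x,a(y))\le2N_0+O(1).
\end{equation}

Let $X=\{y\in\bG:|y|\ge n+N_0\}$. If $y\in X$ and $\Psi(y)<1$, then $\psi_{a(y)}(y)<1$. By Lemma \ref{lem:cutoff}(2), there is then a class $F(y)$ whose hull $H_0(F(y))$ contains the chosen geodesic between levels $n-L$ and $n+L$. The choice of $L$ shows that $F(y)$ is unique, and that
\begin{equation}\label{eq:same}
F(y)=F(y')\quad\text{whenever both are defined and }(y|y')\ge n+L.
\end{equation}
In particular this applies to adjacent vertices of $X$.

Define $\tilde u=u$ outside $X$, and for $y\in X$ set
\begin{equation}\label{eq:tilde}
\tilde u(y):=\sum_{|x|=n}\frac{\psi_x(y)}{\max\{1,\Psi(y)\}}\,u(x)+(1-\Psi(y))_+\,u(F(y)).
\end{equation}
The last term is zero when $\Psi(y)\ge1$. The coefficients are nonnegative and sum to one. By \eqref{eq:same}, $F(y)$ is locally constant on $\{\Psi<1\}$. Since $u$ is bounded, $\tilde u$ is continuous on $\bG$.

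\emph{Local oscillation.} Fix a large constant $C_2$, depending only on $N_0$ and the Cayley graph. For $|z|=n$, let $\operatorname{osc}(z)$ be the largest of the following numbers:
\begin{itemize}
\item $|u(x)-u(z)|$, where $d(x,z)\le C_2$;
\item $|u(F)-u(z)|$, where $H_0(F)$ contains some $x$ with $|x|=n$ and $d(x,z)\le C_2$.
\end{itemize}
As $x$ ranges over level $n$, the sets $\{y:(e|y)_x\le C\}$ of Lemma \ref{lem:hardy} have bounded overlap and lie in $\{|y|\ge n-2C\}$. So for a suitable $c$,
\begin{equation}\label{eq:osc}
\sum_{|z|=n}\operatorname{osc}(z)^p\le C\,T_{n-c}(u).
\end{equation}
Let $y\in\G$ with $|y|\ge n$, and put $z=a(y)$. By \eqref{eq:support} and the choice of $C_2$, every value of $u$ that enters the definition of $\tilde u$ at $y$ or at a neighbor of $y$ is within $\operatorname{osc}(z)$ of $u(z)$.

\emph{Energy.} If $n\le|y|\le n+N_0$, the last observation gives $|\nabla\tilde u|(y)\le2\operatorname{osc}(z)$. Each $z$ arises from boundedly many such $y$. By \eqref{eq:osc}, these levels contribute at most $C\,T_{n-c}(u)$.

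If $|y|>n+N_0$, then every neighbor $y'$ of $y$ lies in $X$. By \eqref{eq:same}, formula \eqref{eq:tilde} writes $\tilde u(y)$ and $\tilde u(y')$ as convex combinations of a common list of values. The vector of coefficients is a uniformly Lipschitz function of $(\psi_x)_x$ for the $\ell^1$ norm. Subtracting $u(z)$ from every value, we find
$$
|\nabla\tilde u|(y)\le C\operatorname{osc}(z)\sum_{\substack{|x|=n\\ d(x,z)\le C_2}}\ \sum_{i=1}^l|\nabla f_i|(x^{-1}y).
$$
The number of terms is bounded, and $|y|\ge n+N$ implies $|x^{-1}y|\ge N$. Take $p$-th powers, sum first over the $y$ with a given $z$, and then use \eqref{eq:osc}. For $N>N_0$ this gives
$$
T_{n+N}(\tilde u)\le C\Big(\sum_{i=1}^lT_N(f_i)\Big)T_{n-c}(u).
$$
The factor in parentheses tends to zero as $N\to\infty$, and is independent of $u$ and $n$. Together with the estimate for the first levels, this proves both inequalities and shows that $\tilde u\in\A_p$.
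\end{proof}

\section{The Critical Exponent}\label{sec:critical}

We now complete the argument outlined in Section \ref{sec:outline}.

\begin{proof}[Proof of Theorem \ref{thm1}]
The function $u'$ of Proposition \ref{prop:cont} satisfies $\|\nabla(u-u')\|_p\le2T_n(u)^{1/p}$, which tends to zero. So we may assume $u\in\A_p$.

Choose $N$ with $\epsilon_N\le1/2$. Fix $n\ge n_0$ and set $m_k=n+k(N+c)$. Let $u_0=u$, and obtain $u_{k+1}$ from $u_k$ by applying Proposition \ref{prop:replace} at level $m_k$. The numbers $E_k=T_{m_k-c}(u_k)$ satisfy
$$
E_{k+1}=T_{m_k+N}(u_{k+1})\le E_k/2.
$$
The functions $u_k$ stabilize on every ball, and their limit $v$ agrees with $u_k$ on $\{|x|\le m_k\}$. Consequently
$$
\sum_{m_k\le|y|<m_{k+1}}|\nabla v|(y)^p\le T_{m_k}(u_{k+1})\le C\,2^{-k}E_0.
$$
With $\alpha=(\ln2)/(N+c)$ we obtain
\begin{equation}\label{eq:decay}
T_{n+t}(v)\le Ce^{-\alpha t}\,T_{n-c}(u)\qquad(t\ge0).
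\end{equation}
Since $v=u$ on $\{|x|\le n\}$, we also have $\|\nabla(u-v)\|_p\le C\,T_{n-c}(u)^{1/p}$. This is less than $\eta$ for large $n$.

By \eqref{eq:decay}, $|\nabla v|(y)=O(e^{-\alpha|y|/p})$. Summing along a geodesic gives $|v(y)-v(y')|=O(e^{-\alpha(y|y')/p})$, so $v$ is H\"older continuous for $\rho$. Finally, for $|y|\ge n$,
$$
|v(y)-u(y)|\le|v(y)-v(a_n(y))|+|u(a_n(y))-u(y)|.
$$
The first term is at most $C\,T_{n-c}(u)^{1/p}$ by \eqref{eq:decay}. The second tends to zero uniformly as $n\to\infty$, by the uniform continuity of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $h>0$ such that the sphere of radius $n$ has at most $e^{hn}$ elements. For $v$ as in Theorem \ref{thm1} and $q<p$, H\"older's inequality gives
$$
\sum_{|y|=n}|\nabla v|(y)^q\le e^{hn(1-q/p)}\,T_n(v)^{q/p}=O\big(e^{n(h-(h+\alpha)q/p)}\big).
$$
Thus $v\in\A_q$ whenever $q>p_0:=\max\{1,ph/(h+\alpha)\}$. By Theorem \ref{thm1}, such functions are dense in $D_p$ for the seminorm $\|\nabla\cdot\|_p$, which proves the first assertion. They are also uniformly dense in $\A_p$. Since $\A_q\subset\A_p$, the two algebras distinguish the same pairs of boundary points.
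\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
The group $\G$ is nonamenable, so $\|f\|_p\le C\|\nabla f\|_p$ for $f\in\ell^p(\G)$. Hence $\ell_pH^1(\G)$ is a Banach space. If it is nonzero, so is every dense subspace. Theorem \ref{thm2} then gives $\ell_qH^1(\G)\ne0$ for some $q\in(1,p)$, and so $p>p(\G)$.

The converse is the well-known injectivity of $\ell_qH^1(\G)\to\ell_pH^1(\G)$ for $q<p$. Indeed, if $u\in D_q$ and $u-b\in\ell^p(\G)$ for a constant $b$, the functions $(|u-b|-t)_+$ have finite support for $t>0$. Applying the inequality above with exponent $q$ and letting $t\to0$ gives $u-b\in\ell^q(\G)$.

Corollary \ref{cor2} follows, because $b_1^{(2)}(\G)$ is the von Neumann dimension of the Hilbert module $\ell_2H^1(\G)$.
\end{proof}

\appendix
\section{Hyperbolic and entropy miscellany}\label{app}

\subsection{Hyperbolic groups}
Besides thinness of finite and ideal triangles, we use the following facts; see \cite{BH,GH}.
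\begin{itemize}
\item[(H1)] If $x,y$ lie at distances $s,t$ from $e$ on geodesics from $e$ to $\xi,\zeta\in\bG$, then
$$
d(x,y)=s+t-2\min\{s,t,(\xi|\zeta)\}+O(1).
$$
For $\xi\neq\zeta$, the product $(\xi|\zeta)_z$ is the distance from $z$ to any geodesic from $\xi$ to $\zeta$, up to $O(1)$.
\item[(H2)] A quasi-geodesic is at bounded Hausdorff distance from any geodesic with the same endpoints. The bound depends only on its constants and on the Cayley graph.
\item[(H3)] The \emph{center} of a finite nonempty set $O\subset\G$ is the set of vertices minimizing $z\mapsto\max_{y\in O}d(z,y)$. It depends equivariantly on $O$ and has diameter $O(1)$.
\item[(H4)] Every infinite subgroup of $\G$ contains an element of infinite order. Such an element has two fixed points in $\partial\G$, and its positive powers send every other point toward one of them.
\end{itemize}

\subsection{Entropy}
Below, $W$ is a random variable with finitely many values.
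\begin{itemize}
\item[(E1)] If $F$ and $G$ are conditionally independent given $W$, then $\Inf(W;F,G)\le\Inf(W;F)+\Inf(W;G)$.
\item[(E2)] Let $W$ consist of $n$ consecutive symbols of a stationary process over a finite alphabet, with entropy rate $h$. The conditional entropy of $W$ given all earlier symbols is $nh$, as is its conditional entropy given all later symbols \cite{Walters}. So in either case the mutual information is $\Ent(W)-nh=o(n)$.
\item[(E3)] For $t>0$, the set $A$ of values taken with probability at least $2^{-t}$ satisfies $|A|\le2^t$. By Markov's inequality, $\mathbb P(W\notin A)\le\Ent(W)/t$.
\end{itemize}

\end{document}
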